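\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{exa}[defn]{Example}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\title{Finite Type and Stable Hypoellipticity for Locally Integrable Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a geometric type to every smooth locally integrable structure, of any rank and corank. It is defined by the superlevel sets of real parts of polynomials in the first integrals. We prove that the type is finite if and only if the associated system of complex vector fields stays hypoelliptic under all perturbations of small positive order, if and only if its smooth vectors are smooth, and if and only if its iterates satisfy a subelliptic estimate. The type is exactly the critical exponent of this estimate. The main step replaces an approximate solution of high frequency by an exact polynomial solution of bounded degree.
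\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{V}$ be a $\cC^\infty$-smooth locally integrable structure of rank $n\geq1$ and corank $m\geq1$, defined near the origin of $\mathbb{R}^N$, $N=m+n$. In suitable coordinates $(x,t)\in\mathbb{R}^m\times\mathbb{R}^n$ it has first integrals
\[
Z(x,t)=x+i\phi(x,t),\qquad \phi(0)=0,\quad \rd_x\phi(0)=0,
\]
with $\phi$ valued in $\mathbb{R}^m$. Let $\rL_1,\dots,\rL_n,\rM_1,\dots,\rM_m$ be the frame dual to $\rd t_1,\dots,\rd t_n,\rd Z_1,\dots,\rd Z_m$. These vector fields commute, and the $\rL_j$ span $\mathcal{V}$. The tangential Cauchy--Riemann system of any CR submanifold of a complex space is of this form. The basic regularity problem is to read off from the map $Z$ whether control of the derivatives of $u$ along $\mathcal{V}$ forces $u$ to be smooth.

For a single vector field, the subelliptic estimates are described by the theory of operators of principal type \cite[Chapter 27]{Ho}. For systems, most of the work concerns real-analytic structures which have corank one or are of tube type, \textit{i.e.} $\phi=\phi(t)$. In corank one F. Treves proposed the openness of $Z$ as the criterion for hypoellipticity. This was proved for tubes by H. M. Maire \cite{Ma}, and under an additional inequality by N. Braun Rodrigues, P. D. Cordaro and G. Petronilho \cite{BCP}. Maire also gave a tube of corank two which is analytic hypoelliptic but not hypoelliptic. For tubes of any corank, Braun Rodrigues \cite{BR} derived microlocal Gevrey hypoellipticity from openness together with a {\L}ojasiewicz inequality with parameters. He obtained $\cC^\infty$ hypoellipticity when the {\L}ojasiewicz exponent is $1/2$. For general structures there are sufficient conditions in terms of Levi forms and brackets, see \cite{AHNP}. There are also representation-theoretic criteria for the much stronger property of maximal hypoellipticity \cite{HN,AMY}.

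J.-L. Journ\'e and J.-M. Tr\'epreau \cite{JT} showed that polynomial tubes of corank one can be hypoelliptic without being subelliptic; see also \cite{DH}. A general theory containing Maire's theorem therefore cannot rest on first order subelliptic estimates. We work instead with the iterates $\rL^\alpha=\rL_1^{\alpha_1}\cdots\rL_n^{\alpha_n}$, whose regularity theory was studied in \cite{BM} for operators of principal type and in \cite{CCP} for tubes. For integers $k,r\geq1$ and a neighborhood $U$ of the origin, consider the estimate
\begin{equation}\label{eq:E}
\|u\|_{H^r}\leq C\sum_{|\alpha|\leq k}\|\rL^\alpha u\|_{L^2},\qquad u\in\cC_c^\infty(U).
\end{equation}

We now state our results. No analyticity, symmetry or Levi form hypothesis is made. We write $\cP_d$ for the space of holomorphic polynomials of degree at most $d$ on $\mathbb{C}^m$.

\begin{defn}\label{def:ridge}
Let $P\in\cP_d$, $h=P\circ Z$, and suppose $\Re h(p)>0$. Let $D$ be the connected component containing $p$ of $\{q\in B(p,\rho):\Re h(q)>0\}$. We call $D$ a \emph{ridge} of degree $d$, center $p$ and length $\rho$ if
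\[
\Re h\leq 2\,\Re h(p)\quad\text{on } D.
\]
Its \emph{width} is the supremum of the radii of the balls contained in $D$. The \emph{type} $\tau\in[1,\infty]$ of $\mathcal{V}$ at the origin is the supremum of all $T$ for which there is a sequence of ridges of one fixed degree, with centers $p_\nu\to0$, lengths $\rho_\nu\to0$, and widths at most $\rho_\nu^T$.
\end{defn}

If a solution $h$ is an open map, then $\Re h$ has no local maximum. Finite type is a uniform version of this: inside a very narrow component of $\{\Re h>0\}$, the value of $\Re h$ can always be doubled within a short distance.

\begin{thm}\label{thm:main}
The following are equivalent, where $U$ stands in each case for some open neighborhood of the origin:
\begin{enumerate}
\item[\textit{1.}] $\tau<\infty$;
\item[\textit{2.}] $\mathcal{V}$ is \emph{stably hypoelliptic}: there is $\epsilon>0$ such that the system $\rL_1+A_1,\dots,\rL_n+A_n$ is hypoelliptic in $U$ for all properly supported $A_j\in\Psi^\epsilon_{1,0}(U)$;
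\item[\textit{3.}] smooth vectors are smooth: if $\rL^\alpha u\in L^2(U)$ for all $\alpha$, then $u\in\cC^\infty(U)$;
\item[\textit{4.}] the estimate \eqref{eq:E} holds for some $k,r\geq1$.
\end{enumerate}
\end{thm}

The equivalence of \textit{1} and \textit{4} holds with the exact exponent.

\begin{thm}\label{thm:sharp}
The type $\tau$ equals the infimum of $k/r$ over all pairs $(k,r)$ for which \eqref{eq:E} holds in some neighborhood of the origin. In particular it does not depend on the coordinates or on the first integrals.
\end{thm}

These statements are analogues, for arbitrary locally integrable systems, of D. Catlin's finite type theorem for the $\bar\partial$-Neumann problem \cite{Ca}. Structures of finite type are hypoelliptic with a finite loss of derivatives. If they are real-analytic, they are also Gevrey-$s$ hypoelliptic for $s>\tau$ (Corollary \ref{cor:reg}). The class contains all subelliptic structures and all tubes satisfying the condition of \cite{BR} in every direction. We do not characterize hypoellipticity without the stability requirement, which is a strictly weaker property (Example \ref{exa:flat}), and our statements are local rather than microlocal.

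That narrow ridges obstruct regularity is the mechanism behind Maire's example. The substance of the theorems is that there is no other obstruction. Failure of \eqref{eq:E} only provides approximate solutions of high frequency. The Baouendi--Treves formula \cite{BT} does not turn them into exact ones, because it amplifies the error exponentially. Instead we choose, among all bounded approximate solutions, $m$ of them with nearly maximal Jacobian. In these coordinates every bounded approximate solution varies slowly. A Wronskian argument then shows that near a suitable peak point the coordinates can be replaced by polynomials in $Z$.

Several ingredients are borrowed. The use of a maximal determinant together with Cramer's rule comes from \cite{NSW}. Peak points are selected as in Ekeland's principle \cite{Ek}. Differentiating a linear system at a generic point and counting dimensions is a familiar device in algebraic geometry.

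\section{Preliminaries}

Suppose that $Z'=Z\circ\kappa$, where $\kappa$ is a local homeomorphism fixing the origin and $\kappa^{\pm1}$ are H\"older of exponent $\vartheta$. The preimage of a ridge for $Z$ of length $\rho$ and width $\delta$ contains a ridge for $Z'$ of length $c\rho^{1/\vartheta}$ and width at most $C\delta^\vartheta$, defined by the same polynomial. Hence
\begin{equation}\label{eq:holder}
\tau(Z')\geq\vartheta^2\,\tau(Z).
\end{equation}
In particular a dilation of $t$ does not change $\tau$. After such a dilation and a cut-off, we may assume that $\phi\in\cC_c^\infty(\mathbb{R}^N)$ and $|\rd\phi|\leq1/2$. The frame $(\rL,\rM)$ is then defined on all of $\mathbb{R}^N$.

We write $\langle z\rangle^2=\sum z_k^2$, and $|P|$ for the Euclidean norm of the coefficients of a polynomial. We fix $\chi\in\cC^\infty_c(B(0,1))$ with $\chi=1$ on $B(0,1/2)$.

Taylor's formula gives the interpolation inequality
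\begin{equation}\label{eq:interp}
|\partial^\alpha f(q)|\leq C_i\Big(\delta^{-|\alpha|}\sup_{B(q,\delta)}|f|+\delta^{i-|\alpha|}\sup_{B(q,\delta)}|\nabla^if|\Big),\qquad|\alpha|<i.
\end{equation}
Applying it in the $x$ variables, with $\delta$ a large multiple of $1/\lambda$, we obtain for $f\in\cC^\infty(\mathbb{R}^N)$ and $i\geq1$:
\begin{equation}\label{eq:growth}
|f|\leq C,\quad \max_k|\rM_kf(p)|\geq\lambda\quad\Longrightarrow\quad\max_{|\beta|\leq i}\,\sup|\rM^\beta f|\geq c_i\lambda^i .
\end{equation}

\begin{lem}\label{lem:markov}
For each $d$ there are $C,\delta_0>0$ such that
\[
\delta^{|\beta|}|\partial^\beta P(Z(q))|\leq C\sup_{B(q,\delta)}|P\circ Z|,\qquad P\in\cP_d,\quad|q|\leq1,\quad 0<\delta\leq\delta_0 .
\]
\end{lem}

\begin{proof}
Otherwise there are $q_\nu\to q$, $\delta_\nu\to0$ and $P_\nu$ such that the polynomials $P_\nu(Z(q_\nu)+\delta_\nu z)$ have norm one and converge to a polynomial vanishing at $Z_x(q)x$ for all real $|x|<1$. This is impossible, since $Z_x(q)$ is invertible.
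\end{proof}

For $f\in\cC_c^\infty(\mathbb{R}^N)$ and $s>0$ set
\[
H_sf(x,t)=(4\pi s)^{-m/2}\int e^{-\langle Z(x,t)-Z(x',t)\rangle^2/4s}f(x',t)\det Z_x(x',t)\,\rd x'.
\]
We use two standard facts from the proof of the approximation formula, see \cite{BT} and \cite[Chapter II]{BCH}: the operator $H_s$ commutes with all $\rL_j$ and $\rM_k$, and $H_sf\to f$ as $s\to0$. Differentiating the kernel gives $\partial_sH_sf=\Delta H_sf$, where $\Delta=\sum\rM_k^2$. Since $\Re\langle Z(x,t)-Z(x',t)\rangle^2\geq\frac34|x-x'|^2$, Schur's test gives
\begin{equation}\label{eq:heat}
\|\rM^\beta H_sf\|_{L^2}\leq C_\beta\, s^{-|\beta|/2}\|f\|_{L^2}.
\end{equation}

\begin{lem}\label{lem:gain}
Assume \eqref{eq:E}, and let $U'\subset U$ be open and $s\in\mathbb{R}$. If $\rL^\alpha u\in H^s_{\rm loc}(U')$ for $|\alpha|\leq k$, then $u\in H^{s+r}_{\rm loc}(U')$.
\end{lem}

\begin{proof}
Let $\psi\in\cC_c^\infty(U')$ and $S_\delta=\psi(1+|D|^2)^{s/2}e^{-\delta|D|^2}\psi$, for $0<\delta<1$. These operators, and their iterated commutators with the $\rL_j$, are bounded in $\Psi^s_{1,0}$. By Leibniz's rule, $\rL^\alpha S_\delta u$ is bounded in $L^2$ for $|\alpha|\leq k$. Apply \eqref{eq:E} to $S_\delta u$ and let $\delta\to0$. We get $S_0u\in H^r$, and $S_0$ is elliptic where $\psi\neq0$.
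\end{proof}

\section{Characterization of the estimate via approximate solutions}

We consider sequences indexed by $\nu$, including a sequence $\lambda=\lambda_\nu\to\infty$, and we omit the index. A sequence of smooth functions is \emph{negligible} if each of its derivatives is uniformly $O(\lambda^{-K})$ for every $K$.

\begin{defn}\label{def:packet}
Let $0<\gamma<1$. A \emph{packet} of exponent $\gamma$ consists of sequences $\lambda\to\infty$, $p\to0$ and $u\in\cC^\infty(\overline{B}(p,\lambda^{-\gamma}))$ such that, for some constant $a\geq1$,
\[
\partial^\alpha u=O(\lambda^{a|\alpha|})\ \text{ for all }\alpha,\qquad \rL_1u,\dots,\rL_nu\ \text{ are negligible},\qquad\max_k|\rM_ku(p)|\geq\lambda .
\]
\end{defn}

Let $\tau_P$ be the supremum of $1/\gamma$ over all packets, with $\tau_P=1$ if there are none. Let $\tau_E$ be the infimum in Theorem \ref{thm:sharp}, with $\inf\emptyset=\infty$. Since \eqref{eq:E} forces $k\geq r$, we have $\tau_E\geq1$.

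\begin{prop}\label{prop:EP}
$\tau_E=\tau_P$.
\end{prop}

\begin{proof}
$\tau_P\leq\tau_E$: Since the frame commutes, \eqref{eq:E} for $(k,r)$ implies \eqref{eq:E} for $(ik,ir)$, for every $i\geq1$. Given a packet, let $f=\chi(\lambda^\gamma(\cdot-p))u$. Then $\rL^\alpha f=O(\lambda^{\gamma|\alpha|})$. By \eqref{eq:growth} and the Sobolev embedding, $\lambda^{ir-N}=O(\lambda^{\gamma ik})$ for all large $i$. Hence $1/\gamma\leq k/r$.

\medskip
$\tau_E\leq\tau_P$: Let $1<T<\tau_E$ and $1/T<\gamma_1<\gamma<1$. We construct a packet of exponent $\gamma$.

\smallskip
\emph{Claim.} For each integer $K\geq1$ there are arbitrarily large $\lambda$, a point $|p|<1/K$ and a function $g\in\cC^\infty(\mathbb{R}^N)$ such that
\begin{equation}\label{eq:claim}
\max_k|\rM_kg(p)|\geq\lambda,\qquad|\rL^\alpha\rM^\beta g|\leq\lambda^{\gamma_1|\alpha|+2|\beta|}\quad\text{for }|\alpha|,|\beta|\leq2K.
\end{equation}

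Choose $\theta\in(1/2,1)$ with $\theta\gamma_1T>1$, and put $c=\min(1-\theta,2\theta-1)$. Choose integers $r$, $k=\lfloor Tr\rfloor$ and $b$ so large that
\begin{equation}\label{eq:choices}
r+N+2\leq\theta\gamma_1(k-N-2K),\qquad 2b>2K+(r+N+2)/c.
\end{equation}
Since $k/r<\tau_E$, there are $f\in\cC_c^\infty(B(0,1/2K))$ with $\|\rL^\alpha f\|_{L^2}\leq1$ for $|\alpha|\leq k$ and with arbitrarily large $H^r$ norm. So for some $\alpha_0,\beta_0$ with $|\alpha_0|+|\beta_0|\leq r$, the supremum of $|\rL^{\alpha_0}\rM^{\beta_0}f|$ can be made arbitrarily large. Write $\sigma=s^{-1/2}$ for $0<s\leq1$. By \eqref{eq:heat} and the Sobolev embedding, uniformly in $f$,
\begin{equation}\label{eq:upper}
\sup|\rL^\alpha\rM^\beta H_sf|\leq C_\beta\,\sigma^{|\beta|+N},\qquad|\alpha|\leq k-N.
\end{equation}
Outside $B(0,1/K)$ the same derivatives are $O(\sigma^{-\infty})$, again uniformly in $f$, by the Gaussian decay of the kernel.

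Taylor's formula in $s$ reads
\[
f=\sum_{i<b}\frac{(-\Delta)^iH_1f}{i!}+\int_0^1\frac{s^{b-1}}{(b-1)!}(-\Delta)^bH_sf\,\rd s.
\]
Put $l=|\beta_0|+2b$. There must be $f$, arbitrarily small $s$, and $\beta_1$ with $|\beta_1|=l$, such that
\begin{equation}\label{eq:lower}
\sup|\rL^{\alpha_0}\rM^{\beta_1}H_sf|\geq\sigma^{2b-1}.
\end{equation}
Indeed, otherwise the formula and \eqref{eq:upper} would bound $\rL^{\alpha_0}\rM^{\beta_0}f$ independently of $f$.

Set $\lambda=\sigma^\theta$ and $\varpi(i)=\max(i,2i-l)$. Let $(\alpha,\beta)$ maximize
\[
\mathcal{N}(\alpha,\beta)=\lambda^{-\gamma_1|\alpha|-\varpi(|\beta|)}\sup|\rL^\alpha\rM^\beta H_sf|\qquad\text{over }|\alpha|\leq k-N,\ |\beta|\leq2l.
\]
By \eqref{eq:lower} and \eqref{eq:upper}, for large $\sigma$,
\[
1\leq\sigma^{(1-\theta)l-r-1}\leq\mathcal{N}(\alpha,\beta)\leq\sigma^{N+1+(1-\theta)l-c\,||\beta|-l|-\theta\gamma_1|\alpha|}.
\]
Thus $\theta\gamma_1|\alpha|+c\,||\beta|-l|\leq r+N+2$. By \eqref{eq:choices}, $|\alpha|\leq k-N-2K$ and $1\leq|\beta|\leq2l-2K$. Moreover, the supremum in $\mathcal{N}(\alpha,\beta)$ is at least $1$, so it is attained at a point $|p|<1/K$.

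Write $\rM^\beta=\rM_i\rM^{\beta'}$, and let $g$ be the multiple of $\rL^\alpha\rM^{\beta'}H_sf$ with $\rM_ig(p)=\lambda$. The increments of $\varpi$ lie between $1$ and $2$, so the maximality of $\mathcal{N}(\alpha,\beta)$ gives \eqref{eq:claim}. This proves the claim.

\smallskip
Now set
\[
u=\sum_{|\alpha|<K}\frac{(t(p)-t)^\alpha}{\alpha!}\rL^\alpha g,\qquad\text{so that}\qquad\rL_ju=\sum_{|\alpha|=K-1}\frac{(t(p)-t)^\alpha}{\alpha!}\rL_j\rL^\alpha g.
\]
We have $\rM_ku(p)=\rM_kg(p)$. On $\overline B(p,\lambda^{-\gamma})$, for $|\alpha|+|\beta|\leq K$,
\[
|\rM^\beta u|\leq e^n\lambda^{2|\beta|},\qquad|\rL^\alpha\rM^\beta\rL_ju|\leq C_K\,\lambda^{2(|\alpha|+|\beta|+1)-(\gamma-\gamma_1)(K-1)}.
\]
Taking $\lambda\geq C_K+K$ and $K=1,2,\dots$, we obtain a packet of exponent $\gamma$ with $a=2$.
\end{proof}

\section{Approximate solutions and ridges}

\begin{prop}\label{prop:easy}
$\tau\leq\tau_P$.
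\end{prop}

\begin{proof}
Take a sequence of ridges $D$ of degree $d\geq1$, with centers $p\to0$, lengths $\rho\to0$ and widths at most $\rho^T$, where $T>1$. Normalize $h=P\circ Z$ so that $h(p)=1$. Put $\Lambda=|P|+1/\rho$ and $\kappa=(\log\Lambda)^2$.

Let $q$ maximize $\Re h-4|\cdot-p|/\rho$ on $\overline D$. Then $\Re h(q)\geq1$ and $|q-p|\leq\rho/4$, so $q\in D$. Moreover $\Re(h-h(q))\leq4|\cdot-q|/\rho$ on $D$. Choose $\psi\in\cC^\infty(\mathbb{R})$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Define
\[
u=\psi(\Re h)\,e^{\kappa(h-h(q))}\ \text{ on }D,\qquad u=0\ \text{ on }B(p,\rho)\setminus D.
\]
This function is smooth in $B(p,\rho)$. Since $\rL_jh=0$, on $B(q,\rho/\kappa)$ we have
\begin{equation}\label{eq:ubounds}
\partial^\alpha u=O((\kappa\Lambda)^{|\alpha|}),\qquad\partial^\alpha\rL_ju=O((\kappa\Lambda)^{|\alpha|+1}e^{-\kappa/2})=O(\Lambda^{-\infty}).
\end{equation}

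Let $\delta$ be the distance from $q$ to $\{|h-h(q)|\geq1/\kappa\}$. The ball $B(q,\min(\delta,\rho/2))$ lies in $D$, so $\delta\leq\rho^T$. Lemma \ref{lem:markov}, applied to $P-h(q)$, together with $h(p)=1$, gives $\Lambda=O(\delta^{-d})$. In the other direction, $1/\delta=O(\kappa\Lambda)$.

At some point at distance $\delta$ from $q$ we have $u=e^\zeta$ with $|\zeta|=1$, and hence $|u-u(q)|\geq1/4$. As $\rL_ju\to0$, there is $q'\in\overline B(q,\delta)$ with $\max_k|\rM_ku(q')|\geq\lambda:=c/\delta$, for a fixed $c>0$. If $1/T<\gamma<1$, then $\overline B(q',\lambda^{-\gamma})\subset B(q,\rho/\kappa)$ for large $\nu$, because $\rho\geq\delta^{1/T}$ and $\kappa=O(\log^2\delta)$. By \eqref{eq:ubounds}, $(\lambda,q',u)$ is a packet of exponent $\gamma$.
\end{proof}

The converse is the main step of the paper.

\begin{thm}\label{thm:exact}
Suppose there is a packet $(\lambda,p,u)$ of exponent $\gamma$, and let $0<\epsilon<1/7$. Then, along a subsequence, there are ridges of one fixed degree, with centers tending to $0$, lengths $\lambda^{-\gamma-62\epsilon}$ and widths $O(1/\lambda)$. Consequently $\tau_P\leq\tau$.
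\end{thm}

\begin{proof}
To avoid repeated extraction of subsequences, we fix a nonprincipal ultrafilter on the index set. All limits and symbols $O$, $o$ refer to it. An inequality is understood to hold for the indices in some member of the ultrafilter. We may assume $|\rM_1u(p)|\geq\lambda$. Write $B_s=\overline B(p,s\lambda^{-\gamma})$ for $0<s\leq1$.

Let $\cA$ be the set of sequences $f\in\cC^\infty(B_1)$ such that all $\rL_jf$ are negligible and, for some $C$ depending on $f$, $\partial^\alpha f=O(\lambda^{C+a|\alpha|})$ for all $\alpha$. This is an algebra, stable under the $\rM_k$. It contains $u$, the $Z_k$, and the constants of size $O(\lambda^C)$. For a scalar or vector valued sequence $f$ put
\[
e_s(f)=\lim\frac{\log\sup_{B_s}|f|}{\log\lambda}.
\]
Taking $\delta=\lambda^{-a-1}$ and $i$ large in \eqref{eq:interp}, we get
\begin{equation}\label{eq:bernstein}
e_{s'}(\rM^\beta f)\leq e_s(f)+(a+1)|\beta|,\qquad f\in\cA,\quad s'<s.
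\end{equation}

\medskip
\emph{Step 1: coordinates with nearly maximal Jacobian.}
Let $v=\rM_1u/\lambda$, and fix an integer $A$ with $A\epsilon\geq m(a+1)+1$. For $y\in\cA^m$ let $J(y)=\det(\rM_ky_i)$. Define
\[
\mu=\sup\big\{e_{s'}(v^AJ(y))\ :\ 0<s'<s\leq1,\ y\in\cA^m,\ e_s(y)\leq0\big\}.
\]
The choice $y=Z$ shows $\mu\geq0$, and \eqref{eq:bernstein} shows $\mu<\infty$. Fix $s_0<s_4$ and $y\in\cA^m$ with $e_{s_4}(y)\leq0$ and $e_{s_0}(v^AJ(y))>\mu-\epsilon$. Dividing $y$ by a constant of size $\lambda^{o(1)}$, we arrange that $|y|\leq1/2$ on $B_{s_4}$. With $c_0=\sup_{B_{s_0}}|v^AJ(y)|$, set
\[
\omega=c_0^{-1}v^AJ(y),\qquad Y_if=c_0^{-1}v^AJ(y_1,\dots,y_{i-1},f,y_{i+1},\dots,y_m).
\]
The $Y_i$ are derivations of $\cA$, and $\sup_{B_{s_0}}|\omega|=1$. We apply the definition of $\mu$ to $y$, and to $y$ with $y_i$ replaced by a normalized multiple of $f$. This gives
\begin{equation}\label{eq:Y}
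e_{s'}(\omega)\leq\epsilon,\qquad e_{s'}(Y_if)\leq e_s(f)+\epsilon,\qquad f\in\cA,\quad s'<s\leq s_4 .
\end{equation}

Where $\omega\neq0$, put $X_i=\omega^{-1}Y_i$. These fields are linear combinations of the $\rM_k$ and satisfy $X_iy_j=\delta_{ij}$. Hence they commute, and $\rM_k=\sum_i(\rM_ky_i)X_i$. For $f\in\cA$ we have $X^\alpha f=\omega^{-2|\alpha|}f_\alpha$, where $f_\alpha\in\cA$ is given recursively by
\[
f_{\alpha+\mathbf{e}_i}=\omega Y_if_\alpha-2|\alpha|(Y_i\omega)f_\alpha .
\]
By \eqref{eq:Y}, $e_{s'}(f_\alpha)\leq e_s(f)+2\epsilon|\alpha|$. Therefore, for $s'<s\leq s_4$, the following hold uniformly on $B_{s'}\cap\{|\omega|\geq\lambda^{-\epsilon}\}$:
\begin{gather}
|X^\alpha f|\leq\lambda^{e+4\epsilon|\alpha|+o(1)}\quad\text{if }e_s(f)\leq e,\label{eq:slow}\\
\rd(X^\alpha f)=\sum_i(X_iX^\alpha f)\,\rd y_i+O(\lambda^{-\infty}),\label{eq:d}\\
|\rM_1u|\geq\lambda^{1-\epsilon}.\label{eq:steep}
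\end{gather}
Formula \eqref{eq:d} holds because $\rL_jf_\alpha$, $\rL_j\omega$ and $\rL_jy$ are negligible. For \eqref{eq:steep}, note that $|v|^A=c_0|\omega|/|J(y)|\geq\lambda^{-2\epsilon-m(a+1)-o(1)}$.

\medskip
\emph{Step 2: Taylor expansion on connected sets.}
Put $\varkappa=\lambda^{-7\epsilon}$. Let $s<s_4$, let $E\subset B_s$ be connected, and let $p_1\in E$. Suppose that $|\omega|\geq\lambda^{-\epsilon/2}$ and $|y-y(p_1)|\leq\varkappa$ on $E$. We claim that for each $f\in\cA$, each $\beta$ and each $K$, if $l'$ is large enough, then
\begin{equation}\label{eq:taylor}
X^\beta f(q)=\sum_{|\alpha|\leq l'}X^{\alpha+\beta}f(p_1)\frac{(y(q)-y(p_1))^\alpha}{\alpha!}+O(\lambda^{-K}),\qquad q\in E.
\end{equation}

Let $E'$ be the union of the closed cubes of a grid of mesh $\lambda^{-C_1}$ which meet $E$. The gradients of $y$ and $\omega$ are bounded by a power of $\lambda$. So, for $C_1$ large, $E'\subset B_{(s+s_4)/2}$, and $|\omega|\geq\lambda^{-\epsilon}$ and $|y-y(p_1)|\leq2\varkappa$ on $E'$. Since $E'$ is a connected union of $O(\lambda^{C_1N})$ cubes, $p_1$ and $q$ are joined in $E'$ by a path of length $O(\lambda^{C_1N})$.

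Fix $q$, and regard the sum in \eqref{eq:taylor} as a function of its base point $p_1$. At the base point $q$ it equals $X^\beta f(q)$. By \eqref{eq:d}, its differential telescopes to
\[
\sum_i\sum_{|\alpha|=l'}X_iX^{\alpha+\beta}f\;\frac{(y(q)-y)^\alpha}{\alpha!}\,\rd y_i+O(\lambda^{-\infty}).
\]
By \eqref{eq:slow} this is $O(\lambda^{C-3\epsilon l'})$ on $E'$, with $C$ independent of $l'$. Integration along the path proves \eqref{eq:taylor}.

\medskip
\emph{Step 3: a Wronskian.}
Choose $d$ so large that, with $l=\lceil(a+2)d/\epsilon\rceil$,
\begin{equation}\label{eq:count}
R:=\dim\cP_d=\binom{d+m}{m}>\binom{l+m-1}{m-1}.
\end{equation}
This is possible because the two sides grow like $d^m$ and $d^{m-1}$. At a point $q$ with $\omega(q)\neq0$, define a linear map $S_q:\cP_d\to\cP_l$ by
\[
(S_qQ)(w)=\sum_{|\alpha|\leq l}\varkappa^{|\alpha|}X^\alpha(Q\circ Z)(q)\frac{w^\alpha}{\alpha!}.
\]
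Let $q\in B_s$, with $s<s_4$. By the chain rule, $(\partial^\beta Q)(Z)=\rM^\beta(Q\circ Z)$ is a combination of the $X^\alpha(Q\circ Z)$ with $|\alpha|\leq|\beta|$. The coefficients are sums of products of $\rM$-derivatives of $y$, of total order $|\beta|$. Using \eqref{eq:bernstein} and $7\epsilon<1$, we find
\begin{equation}\label{eq:inj}
|Q|\leq\lambda^{(a+2)d}\,|S_qQ|,\qquad Q\in\cP_d.
\end{equation}
If also $|\omega(q)|\geq\lambda^{-\epsilon}$, then \eqref{eq:slow}, applied to the monomials in $Z$, gives for each fixed $|\alpha|>l$
\begin{equation}\label{eq:tail}
\varkappa^{|\alpha|}|X^\alpha(Q\circ Z)(q)|\leq\lambda^{-3\epsilon|\alpha|+o(1)}|Q|\leq o(1)\,|S_qQ|.
\end{equation}

Let $W(q)\in\bigwedge^R\cP_l$ be the wedge product of the images under $S_q$ of the monomial basis. By \eqref{eq:inj}, $|W|\geq\lambda^{-(a+2)dR}$. The difference between $\varkappa X_i(S_qQ)$, where $X_i$ acts on $q$, and $\partial_{w_i}(S_qQ)$ only involves derivatives of order $l+1$. By \eqref{eq:tail} it is $o(1)|S_qQ|$, uniformly in $Q$. Computing at each point in a basis of $\cP_d$ whose image there is orthonormal, we obtain
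\begin{equation}\label{eq:W}
|\varkappa X_iW-\partial_{w_i}W|\leq o(1)\,|W|\qquad\text{on }B_s\cap\{|\omega|\geq\lambda^{-\epsilon}\}.
\end{equation}
Here $\partial_{w_i}$ acts on $\bigwedge^R\cP_l$ as a derivation.

The components of $\omega^{2lR}W$ extend to elements of $\cA$, so they are bounded by a power of $\lambda$. Let $F=\omega^bW$, with $b>2lR$. Since $|\omega|=1$ somewhere in $B_{s_0}$, we have $\sup_{B_{s_0}}|F|\geq\lambda^{-(a+2)dR}$ for every $b$. We can therefore fix $b$ so large that
\begin{equation}\label{eq:Fomega}
|F(q)|\geq\tfrac12\sup_{B_{s_0}}|F|\quad\Longrightarrow\quad|\omega(q)|\geq\lambda^{-\epsilon/2}.
\end{equation}
The function $s\mapsto e_s(F)$ is finite and nondecreasing on $[s_0,s_4]$. So there are $s_0<s_1<s_2<s_3<s_4$ with $e_{s_3}(F)<e_{s_1}(F)+\epsilon$. We multiply $F$ by a constant so that $\sup_{B_{s_1}}|F|=1$. Its components remain in $\cA$.

\medskip
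\emph{Step 4: a peak point.}
The vector $G=(y,F)$ satisfies $|G|\leq\lambda^\epsilon$ on $B_{s_3}$, and $|G(q_0)|\geq1$ for some $q_0\in B_{s_1}$. Let $p_1$ maximize $\log|G|-\lambda^{\gamma+\epsilon}|\cdot-q_0|$ on $B_{s_3}$. Then $|G(p_1)|\geq1$ and $|p_1-q_0|=o(\lambda^{-\gamma})$. Put
\[
\eta=\lambda^{-60\epsilon},\qquad\rho=\lambda^{-\gamma-62\epsilon}.
\]
Then $B(p_1,\rho)\subset B_{s_2}$, and $|G|\leq(1+\eta)|G(p_1)|$ on this ball. The function
\[
g=G\cdot\overline{G(p_1)}\,/\,|G(p_1)|^2
\]
belongs to $\cA$. It satisfies $e_{s_3}(g)\leq\epsilon$, $g(p_1)=1$, and $|g|\leq1+\eta$ on $B(p_1,\rho)$.

Let $E$ be the component of $B(p_1,\rho)\cap\{\Re g>1-3\eta\}$ containing $p_1$. On $E$,
\[
|G-G(p_1)|^2\leq\big((1+\eta)^2+1-2(1-3\eta)\big)|G(p_1)|^2\leq9\lambda^{-58\epsilon}.
\]
Since $|y|\leq1/2$, we have $|F(p_1)|\geq\sqrt3/2$, and so $|F|\geq1/2$ on $E$. By \eqref{eq:Fomega}, $|\omega|\geq\lambda^{-\epsilon/2}$ on $E$. Also
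\begin{equation}\label{eq:w}
w(q):=\frac{y(q)-y(p_1)}{\varkappa}=O(\lambda^{-22\epsilon}),\qquad\text{so that}\quad|w|^3=o(\eta)\ \text{ on }E.
\end{equation}
In particular Step 2 applies to $E$.

\medskip
\emph{Step 5: polynomial coordinates.}
By \eqref{eq:slow}, $|X_iF|$ and $|X_i\omega|$ are at most $\lambda^{5\epsilon+o(1)}$ at $p_1$. Since $W$ is a constant multiple of $\omega^{-b}F$, it follows that $|X_iW(p_1)|\leq\lambda^{6\epsilon}|W(p_1)|$. As $\varkappa=\lambda^{-7\epsilon}$, \eqref{eq:W} gives
\[
|\partial_{w_i}W(p_1)|\leq o(1)\,|W(p_1)|.
\]
Let $V$ be the limit of $S_{p_1}(\cP_d)$ in the Grassmannian of $R$-planes in $\cP_l$, and let $v_1,\dots,v_R$ be a basis of $V$. Then $\partial_{w_i}(v_1\wedge\dots\wedge v_R)=0$. Taking the wedge product with $v_j$ shows that $\partial_{w_i}v_j\in V$. Thus $V$ is stable under differentiation.

The differentials at $0$ of the elements of $V$ span the dual of $\mathbb{C}^m$. Indeed, otherwise some nonzero constant vector field $\partial_\zeta$ satisfies $\partial_\zeta\partial^\alpha f(0)=0$ for all $f\in V$ and all $\alpha$. Then $\partial_\zeta f=0$, so $V$ consists of polynomials of degree at most $l$ in $m-1$ variables. This contradicts \eqref{eq:count}.

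Choose $m$ elements of $V$ with linear parts $w_1,\dots,w_m$, and approximate them by elements of $S_{p_1}(\cP_d)$. After subtracting constants and multiplying by a matrix tending to the identity, we obtain $Q\in(\cP_d)^m$ such that $S_{p_1}Q$ has bounded coefficients and
\[
(S_{p_1}Q)(w)=w+\Theta(w)+(\text{terms of order}\geq3),
\]
with $\Theta$ homogeneous of degree two. By \eqref{eq:inj}, $Q\circ Z\in\cA^m$. By \eqref{eq:tail}, its Taylor coefficients in $w$ of any fixed order greater than $l$ are bounded too. Now \eqref{eq:taylor} and \eqref{eq:w} give, uniformly on $E$,
\begin{equation}\label{eq:Q}
Q\circ Z=w+\Theta(w)+o(\eta),\qquad\varkappa X_i(Q\circ Z)=\mathbf{e}_i+o(1).
\end{equation}

\medskip
\emph{Step 6: the ridge.}
By \eqref{eq:slow}, the Taylor coefficients of $g$ in $w$ are bounded. So \eqref{eq:taylor} gives $g=g_2(w)+o(\eta)$ on $E$, where $g_2\in\cP_2$ has bounded coefficients and $g_2(0)=1$. Define
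\[
P=g_2\big(Q-\Theta(Q)\big)-1+2\eta\in\cP_{4d},\qquad h=P\circ Z.
\]
Then $h(p_1)=2\eta$, and by \eqref{eq:Q},
\[
h=g-1+2\eta+o(\eta)\quad\text{on }\overline E.
\]
Let $D$ be the component of $B(p_1,\rho)\cap\{\Re h>0\}$ containing $p_1$. At a point of $D\cap\overline E$ we have $\Re g>1-3\eta$, so this point lies in $E$. Thus $D\cap E$ is open and closed in $D$, and $D\subset E$. It follows that $\Re h\leq3\eta+o(\eta)\leq2h(p_1)$ on $D$. Hence $D$ is a ridge of degree $4d$ and length $\rho$.

It remains to bound its width. On $E$, by \eqref{eq:steep} and \eqref{eq:slow},
\[
\lambda^{1-\epsilon}\leq|\rM_1u|=\Big|\sum_i(\rM_1y_i)X_iu\Big|\leq\lambda^{4\epsilon+o(1)}|\rM_1y|.
\]
Therefore, by \eqref{eq:Q},
\[
|(\partial_1Q)(Z)|=\Big|\sum_i(\rM_1y_i)X_i(Q\circ Z)\Big|\geq\frac{|\rM_1y|}{2\varkappa}\geq\lambda\qquad\text{on }E.
\]
On the other hand $|Q\circ Z|\leq1$ on $E$. By Lemma \ref{lem:markov}, every ball contained in $D$ has radius $O(1/\lambda)$.

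This proves $\tau\geq1/(\gamma+62\epsilon)$. Letting $\epsilon\to0$, we get $\tau\geq\tau_P$.
\end{proof}

\section{Stable hypoellipticity}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Propositions \ref{prop:EP} and \ref{prop:easy} and Theorem \ref{thm:exact} give $\tau_E=\tau_P=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equivalence of \textit{1} and \textit{4} is contained in Theorem \ref{thm:sharp}.

\medskip
\textit{4.} $\Leftrightarrow$ \textit{3.}: Assume \textit{4}. Applying Lemma \ref{lem:gain} repeatedly to all the $\rL^\alpha u$ gives \textit{3}. Conversely, assume \textit{3}. The functions with $\rL^\alpha u\in L^2(U)$ for all $\alpha$ form a Fr\'echet space. By the closed graph theorem, its inclusion in $\cC^\infty(U)$ is continuous. This gives \eqref{eq:E} with $r=1$ on any $U'\Subset U$.

\medskip
\textit{4.} $\Rightarrow$ \textit{2.}: Let $0<\epsilon<r/k$, and suppose that all $(\rL_j+A_j)u$ are smooth in an open set $U'\subset U$. Then $\rL^\alpha u-E_\alpha u\in\cC^\infty(U')$ for some $E_\alpha\in\Psi_{1,0}^{\epsilon|\alpha|}$. Indeed, one can take $E_0=I$ and $E_{\alpha+\mathbf{e}_j}=[\rL_j,E_\alpha]-E_\alpha A_j$. By Lemma \ref{lem:gain}, on any open subset of $U'$, $u\in H^s_{\rm loc}$ implies $u\in H^{s+r-\epsilon k}_{\rm loc}$. So $u$ is smooth in $U'$.

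\medskip
\textit{2.} $\Rightarrow$ \textit{1.}: Suppose $\tau=\infty$, and let $0<\epsilon<1$. By Proposition \ref{prop:easy} there is a packet of exponent $\gamma<\epsilon/6$. Set $\kappa=\lambda^{3\gamma}$ and
\[
f=\chi(\lambda^\gamma(\cdot-p))\,e^{-\kappa(|t-t(p)|^2+\langle Z-Z(p)\rangle^2)}\,u,\qquad\rL_j'=\rL_j+2\kappa(t_j-t_j(p)).
\]
The exponential has modulus at most $e^{-3\kappa|\cdot-p|^2/4}$. Hence $\partial^\alpha f=O(\lambda^{a|\alpha|})$ and $\rL'_jf$ is negligible. Also $\rM_kf(p)=\rM_ku(p)$.

Fix $\ell\geq1$. By \eqref{eq:growth}, $\sup|\rM^\beta f|\geq c_\ell\lambda^{\ell+2}$ for some $|\beta|\leq\ell+2$. Put
\[
f_\ell=\frac{\rM^\beta f}{\sup|\rM^\beta f|},\qquad g_\ell=\big(\chi(\lambda^{-a-1}D)-\chi(\lambda^{-1/2}D)\big)f_\ell .
\]
The operators $\rM_k$ commute with $\rL_j'$, so $\rL_j'f_\ell$ is negligible. The high frequency part $(1-\chi(\lambda^{-a-1}D))f_\ell$ is negligible, by the bounds on the derivatives of $f$. For the low frequency part, we move $\rM^\beta$ onto the convolution kernel and find
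\[
\|\chi(\lambda^{-1/2}D)f_\ell\|_{\cC^\ell}=O(\lambda^{(2\ell+2)/2-\ell-2})=O(\lambda^{-1}).
\]

For each $\ell$ we now select one term of the sequence, with data $\lambda_\ell,p_\ell,\kappa_\ell$. We take it so far out that $\lambda_\ell\geq2^\ell$, that the shells $\lambda_\ell^{1/2}/4\leq|\xi|\leq2\lambda_\ell^{a+1}$ are pairwise disjoint, and that
\[
\|g_\ell-f_\ell\|_{\cC^\ell(\mathbb{R}^N)}\leq2^{-\ell},\qquad\|\rL_j'g_\ell\|_{\cC^{\ell-1}(B(0,1))}\leq2^{-\ell}.
\]
The functions $\pi_\ell(\xi)=\chi(\frac12\lambda_\ell^{-a-1}\xi)-\chi(2\lambda_\ell^{-1/2}\xi)$ are supported in these shells and bounded in $S^0_{1,0}$. Moreover $\pi_\ell=1$ on the spectrum of $g_\ell$. Define
\[
A_j=\sum_\ell2\kappa_\ell\,(t_j-t_j(p_\ell))\,\pi_\ell(D),\qquad u_*=\sum_\ell\ell^{-2}g_\ell .
\]
Then $A_j\in\Psi_{1,0}^{6\gamma}$, and $(\rL_j+A_j)u_*$ is smooth in $B(0,1)$.

The supports of the $f_\ell$ shrink to the origin. So all derivatives of $u_*$ are bounded outside any neighborhood of $0$. If $u_*$ were smooth near $0$, it would be globally Lipschitz. We would then have $\ell^{-2}g_\ell=\pi_\ell(D)u_*=O(\lambda_\ell^{-1/2})$, contradicting $\sup|g_\ell|\geq1/2$. Making the $A_j$ properly supported in $U$ changes $A_ju_*$ by smooth functions. Hence \textit{2} fails for every $\epsilon$ and every $U$.
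\end{proof}

Theorem \ref{thm:main} and \eqref{eq:holder} give an invariance property under maps which need not be differentiable.

\begin{cor}
Suppose that two smooth locally integrable structures have first integrals related by $Z'=Z\circ\kappa$, where $\kappa$ is a bi-H\"older homeomorphism fixing the origin. Then one is stably hypoelliptic at the origin if and only if the other is.
\end{cor}

Recall that $u$ is a Gevrey-$s$ vector if locally $\|\rL^\alpha u\|_{L^2}\leq C^{|\alpha|+1}|\alpha|!^s$ for all $\alpha$.

\begin{cor}\label{cor:reg}
Assume $\tau<\infty$. Then the following hold near the origin.
\begin{enumerate}
\item[\textit{1.}] There is $k_0$ such that, for all $s\in\mathbb{R}$, every distribution with $\rL_1u,\dots,\rL_nu\in H^s_{\rm loc}$ belongs to $H^{s-k_0}_{\rm loc}$.
\item[\textit{2.}] If $\phi$ is real-analytic, then $\mathcal{V}$ is Gevrey-$s$ hypoelliptic for every $s>\tau$. Moreover, for $s\geq1$ and $s'>\tau s$, every Gevrey-$s$ vector belongs to $G^{s'}$.
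\end{enumerate}
\end{cor}

\begin{proof}
Take \eqref{eq:E} with $k/r$ as close to $\tau$ as needed. Iterating Lemma \ref{lem:gain} gives \textit{1} with $k_0=k-r-1$.

In \textit{2} we already know that $u$ is smooth. Since the frame is analytic and commuting, it suffices to prove Gevrey bounds for $\rL^\alpha\rM^\beta u$. Given $i$, choose concentric balls $U_0\supset\dots\supset U_i$ with equally spaced radii, where $U_0$ and $U_i$ do not depend on $i$. Inserting a cut-off in \eqref{eq:E} gives
\begin{equation}\label{eq:step}
\|f\|_{H^r(U_{l+1})}\leq C\sum_{|\alpha|\leq k}i^{k-|\alpha|}\|\rL^\alpha f\|_{L^2(U_l)}.
\end{equation}

Suppose $\rL_ju\in G^s$ for all $j$, with $s\geq k/r$. Let $b_l=\max_{|\beta|\leq rl}\|\rM^\beta u\|_{L^2(U_l)}$. Then \eqref{eq:step} gives $b_{l+1}\leq Ci^{sr}(b_l+C^ii^{srl})$, so $b_i\leq C_1^i\,i^{sri}$. The derivatives $\rL^\alpha\rM^\beta u$ with $\alpha\neq0$ are derivatives of the data. Hence $u\in G^s$.

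If $u$ is a Gevrey-$s$ vector, then $i$ applications of \eqref{eq:step} give
\[
\|\rL^\alpha\rM^\beta u\|_{L^2(U_i)}\leq C^{|\alpha|+i}(|\alpha|+ki)^{s(|\alpha|+ki)},\qquad|\beta|\leq ri.
\]
Hence $u\in G^{sk/r}$.
\end{proof}

\subsection{Maire's example}

The system of \cite{Ma} has first integrals
\[
Z_1=x_1-3it_1,\qquad Z_2=x_2+i(t_1^3+t_1^4t_2).
\]
For small $c>0$ let $h=-i(c^2Z_1+Z_2)-c^3$. Then
\[
\Re h=t_1^3-3c^2t_1-c^3+t_1^4t_2 .
\]
This equals $c^3$ at the point $p$ with $x=0$ and $t=(-c,0)$. For $|t_2|\leq1$, it is negative when $t_1=0$ or $t_1=-2c$, and it is at most $2c^3$ in between. So $p$ is the center of a ridge of degree one, of any length $\rho\leq1$, and of width at most $c$. Thus $\tau=\infty$.

\subsection{Tubes of finite type}

Let $\phi=\phi(t)$, and let $W_0\subset\mathbb{R}^n$ be a ball centered at the origin. Suppose that there are $c>0$ and $T\geq1$ with the following property. For every unit vector $\xi$, and every $t$ in a dense subset of $W_0$, there is a unit speed Lipschitz curve $\Gamma$ from $t$ to $\partial W_0$ with
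\[
\phi(t)\cdot\xi-\phi(\Gamma(s))\cdot\xi\geq c\,s^T .
\]
Then $\tau\leq T$.

To see this, let $f\in\cC_c^\infty(B(0,1))$ be supported over $W_0$, and let $\hat f$ be its Fourier transform in $x$. We have $\partial_t^\alpha(e^{\phi\cdot\xi}\hat f)=e^{\phi\cdot\xi}\widehat{\rL^\alpha f}$. Integrating $k$ times along the curve associated with $\xi/|\xi|$ gives
\[
|\hat f(\xi,t)|\leq C_k|\xi|^{-k/T}\max_{|\alpha|=k}\sup|\rL^\alpha f|.
\]
Apply this to $f=\chi(\lambda^\gamma(\cdot-p))u$, where $u$ is a packet. By \eqref{eq:growth}, $i\leq\gamma k$ for every integer $i<k/T-m$. Letting $k\to\infty$, we get $1/\gamma\leq T$.

By \cite[Proposition 4.2]{BR} and compactness of the sphere, such curves exist when $\phi$ is real-analytic and satisfies condition $(\star)$ of that paper at every $\xi_0\in\mathbb{S}^{m-1}$. One can take $T=1/(1-\theta)$, where $\theta<1$ is the largest of the finitely many {\L}ojasiewicz exponents involved. These structures are therefore stably hypoelliptic, whatever the value of $\theta$.

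\begin{exa}\label{exa:flat}
Let $m=n=1$ and $Z=x+i\phi(t)$, with $\phi$ strictly increasing. It is well known that $\rL_1$ is hypoelliptic. With $\delta=\max_{|t|\leq\rho}|\phi(t)|$, the polynomial $1-z^2/\delta^2$ defines a ridge of center $0$, length $\rho$ and width at most $\sqrt2\,\delta$. For $\phi=t^{2j+1}$, this and the bound above give $\tau=2j+1$, in agreement with the classical gain of $1/(2j+1)$ derivatives. If $\phi$ is flat at $0$, then $\tau=\infty$, so $\rL_1$ is hypoelliptic but not stably hypoelliptic.
\end{exa}

\end{document}
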